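\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\GW}{\mathrm{GW}}
\newcommand{\smax}{\mathrm{smax}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\OO}{\mathcal{O}}
\providecommand{\abs}[1]{\lvert#1\rvert}

\begin{document}

\title[Capacities from arbitrary circle actions]{Symplectic capacities from arbitrary Hamiltonian circle actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

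\begin{abstract}
Let $M$ be a closed symplectic manifold with a nontrivial Hamiltonian circle action. We prove that the Gromov width of $M$ is at most the oscillation of the moment map, with a better bound when the weights at an extremum are large, and that $M$ is strongly uniruled. We also remove the Fano assumption from the formulas of Hwang and Suh for the Gromov width and the Hofer-Zehnder capacity.
\end{abstract}
\maketitle

\section{Introduction}
Gromov~\cite{Gr} discovered that holomorphic spheres limit the size of the balls in a symplectic manifold $(M^{2n},\omega)$. This size is measured by the \textbf{Gromov width}
\[
w_G(M):=\sup\left\{\pi r^2 \mid B^{2n}(r)\text{ embeds symplectically in }M\right\}.
\]
Suppose that $M$ is closed and connected and that $S^1=\R/\Z$ acts on it with moment map $H$. Rotating a gradient line from the minimum $F_{\min}$ to the maximum $F_{\max}$ sweeps out a sphere of area
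\[
\Delta:=H_{\max}-H_{\min},
\]
so one expects $w_G(M)\le\Delta$. However, this sphere is holomorphic for an invariant almost complex structure, while Gromov's argument needs one that is standard on a given ball. Its contribution to a Gromov-Witten invariant may also be cancelled by other curves.

Hwang and Suh~\cite{HS}, extending work of Karshon and Tolman~\cite{KT} and Lu~\cite{Lu}, overcame this under two assumptions. The action must be \textbf{semifree}, that is, free off the fixed set. It must also be \textbf{Fano}, meaning that all nonconstant holomorphic spheres have positive Chern number for some invariant compatible almost complex structure. They proved $w_G(M)\le\Delta\le c_{HZ}(M)$, where $c_{HZ}$ is the Hofer-Zehnder capacity, and computed both capacities when $F_{\max}$ is a point. Their theorem is still applied in this form; see for instance~\cite{Bi}.

In this paper we drop the Fano assumption altogether. For the upper bound on the Gromov width we drop the semifree assumption too. Write $H_{\smax}$ for the second largest critical value of $H$, and $m(F)$ for the sum of the weights at a fixed component $F$.

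\begin{thm}\label{thm:main}
Let $(M^{2n},\omega)$ be a closed connected symplectic manifold with a nontrivial Hamiltonian $S^1$ action.
\begin{enumerate}[(a)]
\item Put $b=\max\{m(F_{\min}),-m(F_{\max})\}$. Then
\[
w_G(M)\le\frac{H_{\max}-H_{\min}}{\lceil b/(n+1)\rceil}\le H_{\max}-H_{\min}.
\]
\item Suppose $F_{\max}$ is a point and some fixed component at level $H_{\smax}$ has no weight less than $-1$. Then $w_G(M)\le H_{\max}-H_{\smax}$. Equality holds if all weights at $F_{\max}$ are $-1$.
\item If the action is semifree and $F_{\max}$ is a point, then
\[
w_G(M)=H_{\max}-H_{\smax},\qquad c_{HZ}(M)=H_{\max}-H_{\min}.
\]
\end{enumerate}
\end{thm}

Applying (a) to all circle subgroups, we see that for an effective Hamiltonian action of a nontrivial torus, $w_G(M)$ is at most the lattice width of the moment polytope. For toric manifolds this was conjectured by Averkov, Hofscheier and Nill~\cite{AHN}. It was proved by Chaidez and Wormleighton~\cite{CW} in dimension four and by Bonala and Cupit-Foutou~\cite{BC} in all dimensions. The latter proof uses minimal rational curves on projective varieties, which are not available for a general Hamiltonian action.

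The closest general result is McDuff's theorem~\cite{Mc} that Hamiltonian $S^1$-manifolds are uniruled. Bai, Shelukhin, Wilkins and Xu~\cite{BSWX} have recently proved geometric uniruledness for finite group actions as well. Neither statement bounds the area of the spheres. McDuff's proof also does not control the number of insertions. She left open whether $M$ is always \textbf{strongly uniruled}, meaning that some three-point invariant in a nonzero class with a point insertion does not vanish. She proved this when the finite stabilizers have order at most two, and when $H^2(M;\Q)$ generates the cohomology. We settle the general case.

\begin{thm}\label{thm:main2}
Let $(M,\omega)$ be a closed connected symplectic manifold with a nontrivial Hamiltonian $S^1$ action. There exist $A\in H_2(M;\Z)$ and $\alpha\in H^*(M;\Q)$ such that
\[
\GW^M_{A,2}([pt],\alpha)\neq0\quad\text{and}\quad 0<\omega(A)\le H_{\max}-H_{\min}.
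\]
By the divisor axiom, $M$ is therefore strongly uniruled.
\end{thm}

The idea of the proof is as follows. The bundle over $S^2$ that defines the Seidel element carries a circle action which rotates the base and fixes one fiber pointwise. An invariant almost complex structure on the bundle can be \emph{arbitrary} on that fiber. The sections in a suitable class through a point of $F_{\min}$ form a compact space of positive virtual dimension, with one obvious fixed point. By localization it cannot be the only one, and every other fixed point has a bubble of area at most $\Delta$ in the fixed fiber.

Localization for circle actions on this bundle was used by McDuff and Tolman~\cite{McT}. In algebraic geometry it underlies the theory of shift operators~\cite{OP,BMO,Ir}, and our proof of Theorem~\ref{thm:main2} is modelled on the relation between shift operators and the quantum differential equation. The formula for $c_{HZ}$ needs none of this. It is a short consequence of~\cite{McT}, close to the treatment of semifree actions in~\cite{Mc}.

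Section~\ref{sec:prelim} collects the results we quote, and Section~\ref{sec:proof} contains the proofs. In Section~\ref{sec:example} we give examples and state two sharper inequalities that we have not been able to prove.

\section{Hamiltonian circle action and Gromov-Witten invariants}\label{sec:prelim}

\subsection{Hamiltonian circle action}
We follow the conventions of~\cite{HS}. The action $\phi_t$ has period one and generator $X$, and $\omega(X,\cdot)=-dH$. In an equivariant Darboux chart centered at a fixed point $y$ with weights $w_1,\dots,w_n$,
\begin{equation}\label{eq:normal}
H=H(y)+\pi\sum_j w_j\abs{x_j}^2 .
\end{equation}
The function $H$ is a perfect Morse-Bott function over $\Q$, and its only local maximum is $F_{\max}$; see~\cite{Ki}. Hence for $F\ne F_{\max}$ the sum $b(F)$ of the positive weights at $F$ is at least $1$. Note that $b(F_{\min})=m(F_{\min})$.

The \textbf{Hofer-Zehnder capacity} $c_{HZ}(M)$ is the supremum of $\max G-\min G$ over all smooth functions $G$ that attain both extrema on open sets and have no nonconstant periodic orbit of period less than $1$.

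\begin{prop}[\cite{KT} Proposition~2.8]\label{prop:KT}
If $F_{\max}$ is a point with all weights $-1$, then $w_G(M)\ge H_{\max}-H_{\smax}$.
\end{prop}

\begin{prop}[\cite{Lu} Corollary~1.19]\label{prop:Lu}
If $\GW^M_{A,3}([pt],[pt],\alpha)\ne0$ for some $\alpha$, then $c_{HZ}(M)\le\omega(A)$.
\end{prop}

We also use Lelong's inequality, as in~\cite{Gr}. Suppose $J$ is compatible with $\omega$ and standard on an embedded ball of capacity $c=\pi r^2$. If a $J$-holomorphic stable map $v$ passes through the center with multiplicity $\nu$, then
\begin{equation}\label{eq:Lelong}
\textstyle\int v^*\omega\ge\nu c .
\end{equation}
Here $\nu$ is the sum of the vanishing orders at all preimages of the center on nonconstant components.

\subsection{Equivariant Gromov-Witten invariants}
Let $N$ be a closed symplectic manifold with a Hamiltonian circle action, possibly trivial, and an invariant compatible almost complex structure. The circle acts on the compact space $\Mbar_k(N,\beta)$ of genus zero stable maps in class $\beta$ with $k$ marked points. We write $H^*_{S^1}$ for equivariant \v{C}ech cohomology over $\Q$, with $H^*_{S^1}(pt)=\Q[\lambda]$. Let $\LL$ be the cotangent line at the first marked point, and let $\psi$ be its equivariant Chern class.

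We use the equivariant virtual class constructed by Hirschi~\cite[Section~5]{Hi} from the global Kuranishi charts of~\cite{AMS,HiS}. Parts (a) and (b) of Theorem~\ref{thm:main} need only the following property.
\begin{enumerate}
\item[(V1)] The virtual class is a $\Q[\lambda]$-linear map $\int\colon H^*_{S^1}(\Mbar_k(N,\beta))\to\Q[\lambda]$ that lowers degree by the virtual dimension. On classes compactly supported in an invariant open set of regular embedded spheres, it is ordinary integration.
\end{enumerate}
The second sentence holds because the obstruction section is transverse to zero at such spheres.

For Theorem~\ref{thm:main2}, put
\[
\langle\tau_j\gamma_1,\gamma_2,\dots,\gamma_k\rangle_\beta^N=\int\psi^j\,\ev_1^*\gamma_1\cdots\ev_k^*\gamma_k ,
\]
and let $\{e_i\}$, $\{e^i\}$ be dual bases of $H^*_{S^1}(N)$ over $\Q[\lambda]$. We use three more standard properties.
\begin{enumerate}
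\item[(V2)] \emph{Localization} \cite[Theorem~5.13]{Hi}. The integral of a class is the integral, over the virtual class of the fixed locus, of its restriction divided by the Euler class of the virtual normal bundle.
\item[(V3)] \emph{Divisor equation.} If $\beta\ne0$, $\deg E=2$, and either $j=0$ or $E\cup\gamma_1=0$, then
$\langle\tau_j\gamma_1,\dots,\gamma_k,E\rangle_\beta=E(\beta)\langle\tau_j\gamma_1,\dots,\gamma_k\rangle_\beta$.
\item[(V4)] \emph{Topological recursion.}
\[
\langle\tau_{j+1}\gamma_1,\gamma_2,\gamma_3\rangle_\beta=\sum_{\substack{\beta_1+\beta_2=\beta\\ \beta_1\ne0}}\sum_i\langle\tau_j\gamma_1,e_i\rangle_{\beta_1}\langle e^i,\gamma_2,\gamma_3\rangle_{\beta_2}.
\]
\end{enumerate}
The divisor and splitting properties of these virtual classes are proved in~\cite{Hi}. As usual, (V4) follows from splitting, since on $\Mbar_3(N,\beta)$ the class $\psi$ is the sum of the boundary divisors separating the first marked point from the other two.

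\subsection{The Seidel bundle}\label{subsec:bundle}
As in~\cite{McT}, let $P=S^3\times_{S^1}M$, where $S^1$ acts by $t\cdot(z_0,z_1,w)=(e^{2\pi it}z_0,e^{2\pi it}z_1,\phi_t(w))$, and let $\pi\colon P\to\PP^1$ be the projection. Let $\vartheta$ be the standard connection form on $S^3$, so that $d\vartheta$ is the area form of total area $1$ on $\PP^1$. Fix $L>H_{\max}$. The form $\omega+d((L-H)\vartheta)$ descends to a symplectic form $\Omega$ on $P$. The $\Omega$-orthogonal complement of the fibers is the horizontal distribution of $\vartheta$, and on it $\Omega=(L-H)\,d\vartheta$.

The circle acts on $P$ by
\[
\theta\cdot[z_0,z_1,w]=[z_0,e^{2\pi i\theta}z_1,w],
\]
with moment map $(L-H)\abs{z_1}^2$. From now on, equivariance on $P$ refers to this action. It fixes the fiber $M_0=\{z_1=0\}$ pointwise, with normal weight $1$. It acts on $M_\infty=\{z_0=0\}$ by $\phi^{-1}$, with normal weight $-1$.

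On $P\setminus M_\infty$ we use the coordinates
\[
(r,\theta,w)\mapsto[\sqrt{1-r^2},\,re^{2\pi i\theta},\,w],
\]
which identify $M_0$ with $M$. In these coordinates the action translates $\theta$,
\begin{equation}\label{eq:Omega}
\Omega=\omega+d\bigl((L-H)r^2d\theta\bigr),
\end{equation}
and the horizontal distribution is spanned by $\partial_r$ and $\partial_\theta+r^2X$.

Counting sections of $P$ defines the Seidel element $S(\phi)$ in the small quantum cohomology of $M$, in which curves of class $A$ are weighted by $q^{c_1(A)}t^{\omega(A)}$. We quote the following in the cohomological form of~\cite[Section~2]{HS}.

\begin{thm}[\cite{McT} Theorems~1.10 and~1.15]\label{thm:MT}
If the action is semifree, then all exponents of $t$ in $S(\phi)$ are at least $-H_{\max}$, and
\[
S(\phi)*[F_{\min}]=1\otimes q^{m(F_{\min})}t^{-H_{\min}}+(\text{higher powers of }t).
\]
\end{thm}

\section{Proof of theorems}\label{sec:proof}

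Throughout this section we fix the following data:
\begin{itemize}
\item a fixed component $F\ne F_{\max}$ whose weights $w_1,\dots,w_n$ are all at least $-1$, for example $F=F_{\min}$;
\item a point $y\in F$;
\item an $\omega$-compatible almost complex structure $J$ on $M$ such that $J(y)$ commutes with the circle action on $T_yM$.
\end{itemize}
No other invariance of $J$ is assumed. The condition at $y$ can always be arranged by pushing $J$ forward by a Hamiltonian diffeomorphism that fixes $y$ and is supported near it. Indeed, the derivative of such a map at $y$ can be any linear symplectic map.

\subsection{Invariant sections}
Choose an invariant compatible $J'$ on $M$ with $J'(y)=J(y)$. Choose a smooth path $J_r$, $0\le r\le1$, of compatible structures with $J_r=J$ near $r=0$, $J_r=J'$ near $r=1$, and $J_r(y)=J(y)$ for all $r$. Define $\widetilde J$ on $P$ to be $J_r$ on the fibers, in the coordinates above, and the lift of the complex structure of $\PP^1$ on the horizontal distribution. It extends over $M_\infty$ because $J'$ is invariant.

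The structure $\widetilde J$ is invariant and $\Omega$-compatible, $\pi$ is holomorphic, and $\widetilde J|_{M_0}=J$. On a holomorphic section the vertical part of $\Omega$ is nonnegative, so
\begin{equation}\label{eq:lower}
\text{every holomorphic section has area at least }L-H_{\max}.
\end{equation}

The section $S^3\times_{S^1}\{y\}$ is holomorphic and has area $L-H(F)$. Let $\sigma$ be its class and put $\Mbar=\Mbar_1(P,\sigma)$. Let $u\in\Mbar$ be this section, marked at $y\in M_0$.

We next choose a constraint for the marked point. For small $\epsilon>0$, let $D$ be the disc in the chart~\eqref{eq:normal} on which $H\ge H(F)-\epsilon$ and $x_j=0$ whenever $w_j\ge0$. Put
\[
K=D\cup\{H\le H(F)-\epsilon\}\subset M=M_0 .
\]
Then $H\le H(F)$ on $K$, with equality only at $y$. Since $H$ is perfect, $\partial D$ bounds a rational chain in $\{H\le H(F)-\epsilon\}$. So $D$ extends to a cycle in $K$, which is dual to a class in $H^*(M,M\setminus K;\Q)$. Its product with the equivariant Thom class of $M_0$ is a class
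\[
\eta\in H^*_{S^1}(P,P\setminus K)
\]
which near $y$ is the equivariant Thom class of $D\subset P$. If $F=F_{\min}$, then $K=\{y\}$ and $\eta$ is the class of this point. Finally, put
\[
Y=\ev^{-1}(K)\subset\Mbar,\qquad Z=Y^{S^1}\setminus\{u\}.
\]

\begin{lem}\label{lem:regular}
The curve $u$ is regular and $\ev$ is transverse to $D$ at $u$. Near $u$, the space $Y$ is a manifold of real dimension $2b(F)$, and all weights of $T_uY$ are nonzero. In particular $Z$ is compact.
\end{lem}

\begin{proof}
The section $u$ is horizontal and $J_r(y)$ does not depend on $r$. Hence the vertical part of the linearized operator is the standard Cauchy-Riemann operator on
\[
V=S^3\times_{S^1}T_yM=\textstyle\bigoplus_j\OO(w_j).
\]
It is surjective because $w_j\ge-1$. Thus $u$ is regular and $T_u\Mbar=T_0\PP^1\oplus H^0(V)$.

The image of $d\,\ev$ is the sum of $T_0\PP^1$ and the weight spaces with $w_j\ge0$, which is a complement of $T_yD$. So $T_uY$ consists of the sections of $V$ that vanish at $0$. It has the basis $z_0^{w_j-k}z_1^k$ with $1\le k\le w_j$, and the weight of such a monomial is $-k\neq 0$.
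\end{proof}

A stable map in class $\sigma$ has exactly one component $\Sigma_0$ that is a section. All other components lie in fibers.

\begin{lem}\label{lem:fixed}
Let $v\in Z$. The components of $v$ in $M_0$ form a tree $T$ of area $a>0$, which contains the marked point. If $w_0\in M$ is the image of the node joining $T$ to $\Sigma_0$, then there is a critical value $h$ of $H$ with
\[
H(F)+a\le h\le H(w_0).
\]
In particular $a\le H_{\max}-H(F)$.
\end{lem}

\begin{proof}
The image of $v$ is invariant. So the vertical components lie in $M_0$ or $M_\infty$, and the section has the form $(r,\theta)\mapsto(r,\theta,w(r))$. The complex structure of $\PP^1$ takes $r(1-r^2)\partial_r$ to $\partial_\theta/2\pi$, and the vertical part of $\partial_\theta$ is $-r^2X$. The Cauchy-Riemann equation is therefore
\begin{equation}\label{eq:ode}
w'(r)=\frac{r}{2\pi(1-r^2)}\,J_rX(w(r)).
\end{equation}
Since $dH(J_rX)=-\omega(X,J_rX)\le0$, the function $H(w(r))$ is nonincreasing. As $r\to1$, the point $w(r)$ tends to a fixed point of $\phi$, because the section meets $M_\infty$ in a fixed point. Let $h$ be the value of $H$ there, so that $h\le H(w(0))$.

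By~\eqref{eq:Omega} and Stokes' theorem, the section has area $L-h$. Let $a$ and $a'$ be the areas of the components in $M_0$ and $M_\infty$. The total area is $L-H(F)$, so
\begin{equation}\label{eq:area}
h=H(F)+a+a'.
\end{equation}

Suppose $a=0$. There is only one marked point, so by stability no component lies in $M_0$. The marked point is then on $\Sigma_0$, and $w(0)\in K$. Hence
\[
H(F)\ge H(w(0))\ge h=H(F)+a',
\]
which forces $w(0)=y$ and $a'=0$. Equation~\eqref{eq:ode} is smooth at $r=0$ and $X(y)=0$, so $w\equiv y$. Thus $v=u$, a contradiction.

So $a>0$. The point of $\Sigma_0$ over $0$ is then a node, and the marked point lies on the tree $T$ attached there. The inequalities follow from~\eqref{eq:area} with $w_0=w(0)$.
\end{proof}

\subsection{Localization}
The next proposition is a form of the classical fact that a circle cannot act on a closed oriented manifold of positive dimension with exactly one fixed point.

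\begin{prop}\label{prop:key}
Suppose $\psi^k$ restricts to zero in $H^*_{S^1}(Z)$. Then $k\ge b(F)$ and $\int\psi^k\,\ev^*\eta\ne0$. In particular, $Z$ is not empty.
\end{prop}

\begin{proof}
The class $\ev^*\eta$ lies in $H^*_{S^1}(\Mbar,\Mbar\setminus Y)$. Every \v{C}ech class on $Y$ extends to a neighborhood, uniquely up to shrinking it. So
\[
I\colon H^*_{S^1}(Y)\to\Q[\lambda],\qquad I(\gamma)=\int\gamma\cup\ev^*\eta,
\]
is a well-defined $\Q[\lambda]$-linear map.

Let $\tau\in H^{2b(F)}_{S^1}(Y)$ be the Thom class of the point $u$, which exists by Lemma~\ref{lem:regular}. By transversality, $\tau\cup\ev^*\eta$ is the Thom class of $u$ in $\Mbar$. Hence $I(\tau)=\pm1$ by (V1). Moreover, $\tau|_Z=0$ and $\tau|_u=e\lambda^{b(F)}$, where $e\ne0$ is the product of the weights of $T_uY$.

The circle rotates the domain of $u$ with weight $1$ at the marked point, so $\psi|_u=-\lambda$. Therefore the class
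\[
e\lambda^{b(F)}\psi^k-(-\lambda)^k\tau
\]
vanishes on $Y^{S^1}=\{u\}\sqcup Z$. By Borel's localization theorem for compact spaces \cite[Chapter~III]{Hs}, it is annihilated by a power of $\lambda$. Applying $I$ gives
\[
e\lambda^{b(F)}I(\psi^k)=\pm\lambda^k .
\]
Thus $I(\psi^k)\ne0$, and $k\ge b(F)$ because $I(\psi^k)$ is a polynomial. If $Z$ were empty we could take $k=0$, contradicting $b(F)\ge1$.
\end{proof}

A large ball forces a small power of $\psi$ to vanish.

\begin{lem}\label{lem:nilpotent}
Let $F=F_{\min}$. Suppose $J$ is standard on an embedded ball of capacity $c$ centered at $y$, and put $\ell=\lfloor\Delta/c\rfloor$. Then $\psi^{(n+1)\ell}$ restricts to zero on $Z$.
\end{lem}

\begin{proof}
We construct a nowhere vanishing invariant section of the bundle $\bigoplus_{k=1}^{\ell}(\LL^k)^{\oplus(n+1)}$ over $Z$. This suffices, since its Euler class is $(\ell!)^{n+1}\psi^{(n+1)\ell}$.

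Let $v\in Z$ have domain $\Sigma$, and let $C\subset T$ be the component containing the marked point. By Lemma~\ref{lem:fixed} and~\eqref{eq:Lelong}, the tree $T$ passes through $y$ with multiplicity at most $\ell$.

Choose a nonzero tangent vector $\xi$ at the marked point. There is a unique meromorphic function $f$ on $\Sigma$ such that
\begin{itemize}
\item its only pole is a simple pole at the marked point, and $d(1/f)(\xi)=1$;
\item it vanishes on $\Sigma_0$.
\end{itemize}
It has degree one on $C$ and is constant on every other component. Since $H^1(\Sigma,\OO)=0$, it varies continuously with $(v,\xi)$.

Fix a smooth function $\chi\ge0$ on $P$ that vanishes near $y$ and is positive on $M_0$ outside a smaller concentric ball. Then $\chi\Omega$ has positive integral over every nonconstant holomorphic sphere in $M_0$, since such a sphere must leave the ball. For $1\le k\le\ell$, let $A_k\in\C^n$ be the $k$-th Taylor coefficient of $v|_C$ at the marked point. Here we use the coordinate $1/f$ on $C$ and the coordinates of the ball on $M_0$. Also put
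\[
B_k=\int_\Sigma f^k\,v^*(\chi\Omega)\in\C .
\]
The integrand vanishes near the pole of $f$.

Both $A_k$ and $B_k$ are homogeneous of degree $k$ in $\xi$. They are continuous under Gromov convergence, because maps converge smoothly near the marked point and no area is lost at the nodes. They depend only on $v|_T$, so they are invariant under the circle. Thus $(A_k,B_k)_{k\le\ell}$ is an invariant section of our bundle.

If $v|_C$ is not constant, it vanishes to order at most $\ell$ at the marked point. So some $A_k$ is nonzero.

Suppose $v|_C$ is constant. By stability, $C$ has $s\ge1$ nodes other than the one leading to $\Sigma_0$. The subtree beyond each of them has no marked point, so it contains a nonconstant component through $y$. Hence $s\le\ell$. On these subtrees $f$ takes distinct nonzero values $f_1,\dots,f_s$, and $f=0$ beyond the remaining node. Therefore $B_k=\sum_{i=1}^s c_if_i^k$ with all $c_i>0$. By the Vandermonde determinant, one of $B_1,\dots,B_s$ is nonzero.
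\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:main}}]
Take an embedded closed ball of capacity $c$ and a compatible $J$ that is standard on it. Moving both by a Hamiltonian diffeomorphism, we may place the center at any chosen point and arrange our condition on $J(y)$.

(a) Reversing the action if necessary, assume $b=m(F_{\min})$. Take $F=F_{\min}$ and center the ball at $y$. Lemma~\ref{lem:nilpotent} and Proposition~\ref{prop:key} give $(n+1)\lfloor\Delta/c\rfloor\ge b$. Hence $\Delta/c\ge\lceil b/(n+1)\rceil$.

(b) Let $F$ be the given component at level $H_{\smax}$, and center the ball at the point $F_{\max}$. By Proposition~\ref{prop:key} there is some $v\in Z$. The critical value $h$ of Lemma~\ref{lem:fixed} exceeds $H_{\smax}$, so $h=H_{\max}$ and $w_0=F_{\max}$. Thus $T$ is a connected nonconstant $J$-holomorphic curve through the center, of area at most $H_{\max}-H_{\smax}$. By~\eqref{eq:Lelong}, $c\le H_{\max}-H_{\smax}$. The case of equality follows from Proposition~\ref{prop:KT}.

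(c) A semifree action has all weights in $\{-1,0,1\}$, so the first formula follows from (b).

The inequality $c_{HZ}(M)\ge\Delta$ is proved in~\cite{HS} without using the Fano condition. Take $G=g\circ H$, where $0\le g'\le1$ and $g$ is constant near $H_{\min}$ and $H_{\max}$. Its nonconstant orbits have period $1/g'\ge1$, and its oscillation can be arbitrarily close to $\Delta$.

For the opposite inequality, reverse the action so that $F_{\min}$ is a point. By Theorem~\ref{thm:MT}, the coefficient of $t^{-H_{\min}}$ in
\[
\int_M\bigl(S(\phi)*[pt]\bigr)\cup[pt]
\]
is nonzero. Hence there are a term $\alpha\otimes q^dt^\kappa$ of $S(\phi)$ and a class $A$ with
\[
\GW^M_{A,3}(\alpha,[pt],[pt])\ne0,\qquad\kappa+\omega(A)=-H_{\min}.
\]
Since $\kappa\ge-H_{\max}$, we have $\omega(A)\le\Delta$. Now apply Proposition~\ref{prop:Lu}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:main2}}]
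Suppose that $\langle[pt],\alpha\rangle^M_A=0$ for all $\alpha$ and all $A$ with $0<\omega(A)\le\Delta$. Take $F=F_{\min}$, with $J$ standard on a small ball centered at $y$.

\emph{Step 1. We have $\langle\tau_k[pt],\alpha\rangle^M_A=0$ for all $k$, all $\alpha$, and all such $A$.}

Choose $E\in H^2(M;\Q)$ with $E(A)\ne0$. By (V3) and (V4),
\[
E(A)\langle\tau_{k+1}[pt],\alpha\rangle_A=\sum_{A_1\ne0}\sum_i\langle\tau_k[pt],e_i\rangle_{A_1}\langle e^i,\alpha,E\rangle_{A-A_1}.
\]
Only classes with $0<\omega(A_1)\le\omega(A)$ contribute, so the claim follows by induction on $k$.

\emph{Step 2. If $\beta\in H_2(P;\Z)$ satisfies $\pi_*\beta=0$ and $0<\Omega(\beta)\le\Delta$, then $\langle\tau_k\eta,\gamma\rangle^P_\beta=0$ for all $k$ and $\gamma$.}

Curves in class $\beta$ lie in fibers, and the fixed ones lie in $M_0$ or $M_\infty$. The class $\eta$ vanishes on $M_\infty$ and restricts to $\lambda[pt]$ on $M_0$.

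Along a curve in $M_0$, the fixed part of the linearized operator is the linearized operator for $M$. The moving part is $\bar\partial$ on the trivial line bundle of weight $1$. In genus zero this is surjective, with the constants as kernel. So these curves carry the virtual class of $M$, and their virtual normal bundle has Euler class $\lambda$. By (V2),
\[
\langle\tau_k\eta,\gamma\rangle^P_\beta=\sum_{A\mapsto\beta}\langle\tau_k[pt],\gamma|_{M_0}\rangle^M_A ,
\]
where the right side is extended $\Q[\lambda]$-linearly. This is zero by Step~1.

\emph{Step 3. The numbers $g_k=\langle\tau_k\eta\rangle^P_\sigma\in\Q[\lambda]$ all vanish.}

Now let $E\in H^2_{S^1}(P)$ be the class of $M_\infty$. Then $E\cup\eta=0$, $E^2=-\lambda E$, and $E(\beta)$ is the degree of $\beta$ over $\PP^1$. By (V3) and (V4),
\[
g_{k+1}=\langle\tau_{k+1}\eta,E,E\rangle_\sigma=\sum_{\substack{\beta_1+\beta_2=\sigma\\ \beta_1\ne0}}\sum_i\langle\tau_k\eta,e_i\rangle_{\beta_1}\langle e^i,E,E\rangle_{\beta_2}.
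\]
Since $\pi$ is holomorphic, in any nonzero term one of $\beta_1,\beta_2$ has degree $1$ and the other has degree $0$. There are three cases.
\begin{itemize}
\item The terms with $\beta_2=0$ add up to $\langle\tau_k\eta,E^2\rangle_\sigma=-\lambda g_k$.
\item If $\beta_2\ne0$ has degree $0$, the second factor vanishes by (V3).
\item If $\beta_2$ has degree $1$ and contributes, then $\Omega(\beta_2)\ge L-H_{\max}$ by~\eqref{eq:lower}. As $\Omega(\sigma)=L-H_{\min}$, this gives $\Omega(\beta_1)\le\Delta$. The first factor then vanishes by Step~2.
\end{itemize}
Hence $g_{k+1}=-\lambda g_k$. By Lemma~\ref{lem:regular}, $g_0$ has degree $-2b(F_{\min})<0$, so it is zero. Thus $g_k=0$ for all $k$.

On the other hand, Lemma~\ref{lem:nilpotent} and Proposition~\ref{prop:key} show that $g_k\ne0$ for large $k$. This contradiction proves the theorem.
\end{proof}

\section{Examples}\label{sec:example}
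We begin with actions that are not covered by~\cite{HS}.

\begin{exmp}
Give the lines in $\PP^2$ area $1$, and take the semifree action for which $F_{\max}$ is a point and $F_{\min}$ is a line, with $H_{\min}=0$. Blow up $k\ge3$ points of $F_{\min}$ equivariantly, with sizes $\epsilon_1>\dots>\epsilon_k$ of sum less than $1$. This creates isolated fixed points at the levels $\epsilon_i$, with weights $(1,-1)$.

The new minimum is a fixed sphere with Chern number $3-k\le0$. It is holomorphic for every invariant almost complex structure, so the action is not Fano. Theorem~\ref{thm:main}~(c) gives
\[
w_G=1-\epsilon_1,\qquad c_{HZ}=1 .
\]
A further small blow up at the fixed point of level $\epsilon_k$ creates a sphere with stabilizer $\Z/2$. The action is no longer semifree, but part (b) still gives $w_G=1-\epsilon_1$.
\end{exmp}

The first inequality of Theorem~\ref{thm:main}~(a) is attained for every value of the denominator.

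\begin{exmp}
Let $1\le k<n$, and let $S^1$ act on $\PP^n$ with weights $(0,k-1,k,\dots,k)$ on the homogeneous coordinates. If lines have area $1$, then $\Delta=k$ and $m(F_{\min})=nk-1$. Since $\lceil(nk-1)/(n+1)\rceil=k$, part (a) gives the sharp bound $w_G(\PP^n)\le1$.
\end{exmp}

The condition on the weights at level $H_{\smax}$ in part (b) cannot be dropped. The monotone case of the next example appears in~\cite[Section~4]{HS}.

\begin{exmp}
For $0<s<t$, take the toric manifold whose moment polygon has vertices $(0,0)$, $(s,0)$, $(s+t,t)$ and $(0,t)$. Let $H$ be minus the sum of the two coordinates. The maximum is a point with weights $(-1,-1)$. The next fixed point lies over $(s,0)$ and has weights $(1,-2)$, and $H_{\max}-H_{\smax}=s$. However, the polygon contains the triangle with vertices $(0,0)$, $(0,t)$ and $(t,t)$, so $w_G\ge t>s$.
\end{exmp}

\begin{rem}
The examples in~\cite[Section~4]{HS} show that the equalities of Theorem~\ref{thm:main}~(c) fail if either of the two remaining assumptions is removed. Two natural inequalities are left open by this paper.
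\begin{enumerate}[(i)]
\item Does $c_{HZ}(M)\le\Delta$ hold whenever $F_{\max}$ is a point, even if the action is not semifree? The trees of Lemma~\ref{lem:fixed} rise above $F_{\min}$, but we cannot show that they reach $F_{\max}$.
\item Can $b$ be replaced by $m(F_{\min})-m(F_{\max})$ in part (a)? The resulting bound would be an equality for every nontrivial linear action on $\PP^n$. Our bound is within a factor of two of it.
\end{enumerate}
\end{rem}

\begin{thebibliography}{BSWX}

\bibitem[AMS]{AMS} M. Abouzaid, M. McLean and I. Smith, \emph{Complex cobordism, Hamiltonian loops and global Kuranishi charts}, arXiv:2110.14320.

\bibitem[AHN]{AHN} G. Averkov, J. Hofscheier and B. Nill, \emph{Generalized flatness constants, spanning lattice polytopes, and the Gromov width}, arXiv:1911.03511.

\bibitem[BSWX]{BSWX} S. Bai, E. Shelukhin, N. Wilkins and G. Xu, \emph{Quantum Steenrod powers and Hamiltonian maps}, arXiv:2607.25960.

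\bibitem[Bi]{Bi} J. Bimmermann, \emph{Maximal Weinstein neighborhoods of symmetric R-spaces and their symplectic capacities}, arXiv:2505.02731.

\bibitem[BC]{BC} N. C. Bonala and S. Cupit-Foutou, \emph{A note on the Gromov width of toric manifolds}, arXiv:2211.04378.

\bibitem[BMO]{BMO} A. Braverman, D. Maulik and A. Okounkov, \emph{Quantum cohomology of the Springer resolution}, Adv. Math. \textbf{227} (2011), 421--458.

\bibitem[CW]{CW} J. Chaidez and B. Wormleighton, \emph{ECH embedding obstructions for rational surfaces}, preprint, 2020.

\bibitem[Gr]{Gr} M. Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. \textbf{82} (1985), 307--347.

\bibitem[Hi]{Hi} A. Hirschi, \emph{Properties of Gromov-Witten invariants defined via global Kuranishi charts}, arXiv:2312.03625.

\bibitem[HiS]{HiS} A. Hirschi and M. Swaminathan, \emph{Global Kuranishi charts and a product formula in symplectic Gromov-Witten theory}, arXiv:2212.11797.

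\bibitem[Hs]{Hs} W.-Y. Hsiang, \emph{Cohomology theory of topological transformation groups}, Springer, 1975.

\bibitem[HS]{HS} T. Hwang and D. Y. Suh, \emph{Symplectic capacities from Hamiltonian circle actions}, arXiv:1305.2989.

\bibitem[Ir]{Ir} H. Iritani, \emph{Shift operators and toric mirror theorem}, Geom. Topol. \textbf{21} (2017), 315--343.

\bibitem[KT]{KT} Y. Karshon and S. Tolman, \emph{The Gromov width of complex Grassmannians}, Algebr. Geom. Topol. \textbf{5} (2005), 911--922.

\bibitem[Ki]{Ki} F. Kirwan, \emph{Cohomology of quotients in symplectic and algebraic geometry}, Princeton University Press, 1984.

\bibitem[Lu]{Lu} G. Lu, \emph{Gromov-Witten invariants and pseudo symplectic capacities}, Israel J. Math. \textbf{156} (2006), 1--63.

\bibitem[Mc]{Mc} D. McDuff, \emph{Hamiltonian $S^1$-manifolds are uniruled}, Duke Math. J. \textbf{146} (2009), 449--507.

\bibitem[McT]{McT} D. McDuff and S. Tolman, \emph{Topological properties of Hamiltonian circle actions}, Int. Math. Res. Pap. (2006), Art. ID 72826.

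\bibitem[OP]{OP} A. Okounkov and R. Pandharipande, \emph{The quantum differential equation of the Hilbert scheme of points in the plane}, Transform. Groups \textbf{15} (2010), 965--982.

\end{thebibliography}

\end{document}
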